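# The optimal $L^p$ range for parabolic equations and systems with measurable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponents $p$ for which $L^p$ gradient estimates hold for parabolic equations and systems whose coefficients are merely measurable in time and space. For ellipticity constant $K$ the range is $\frac{2K}{K+1}<p<\frac{2K}{K-1}$, in every dimension. We prove this for the conormal and Dirichlet problems on convex and on Reifenberg-flat domains, and we prove interior regularity at both endpoints. The same range holds for $u_t=a(t,x)\Delta u+F$. This closes the gap left by Krylov and by Dong and Li in one space dimension, and gives the optimal exponent in the Alexandrov maximum principle there.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a domain, let $d,m\ge1$, and let $\lambda>0$. We study
$$u_t-\operatorname{div}(A\,Du)+\lambda u=\operatorname{div}F'-\sqrt\lambda\,F_0\qquad\text{in }\mathbb R\times\Omega \tag{1.1}$$
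for $\mathbb R^m$-valued $u$, with the conormal or the Dirichlet boundary condition. The linear maps $A(t,x)$ of $\mathbb R^{m\times d}$ are only assumed to be measurable and *$K$-elliptic* for some $K>1$:
$$|\xi|^2+|A\xi|^2\le (K+K^{-1})\,A\xi\cdot\xi\qquad(\xi\in\mathbb R^{m\times d}). \tag{1.2}$$
Here $|\cdot|$ is the Euclidean norm. For symmetric $A$, (1.2) says $K^{-1}\le A\le K$. Every bounded $A$ with $A\xi\cdot\xi\ge c|\xi|^2$ satisfies (1.2) for some $K$. Complex coefficients are included by doubling $m$. Put
$$k=\frac{K-1}{K+1},\qquad p_-=\frac{2K}{K+1},\qquad p_+=\frac{2K}{K-1},\qquad p^*=\max(p,p').$$
Then (1.2) is equivalent to $|A\xi-\xi|\le k|A\xi+\xi|$, and
$$p_-<p<p_+\iff |1-2/p|<1/K\iff k(p^*-1)<1 .$$

### Known results

If $A$ has small mean oscillation in suitable variables, $L^p$ estimates hold for any given $p\in(1,\infty)$ [K2, DK]. Dong, Jung and Kim [DJK] proved this for the conormal problem on Reifenberg-flat domains, with $A$ measurable in $t$ and of small mean oscillation in $x$. Without regularity of $A$, estimates were known for $p$ in a small neighbourhood of $2$ [GS, ABES].

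The optimal range was not known even for scalar equations with $d=1$. In that case Krylov [K3] gave counterexamples for $p\notin[3/2,3]$, with $K$ depending on $p$. The best result is due to Dong and Li [DL]. They proved the estimates for $|p-2|<c/K$, with a small absolute constant $c$, and gave counterexamples at $p=p_\pm$. They left open the endpoints of the solvability interval and the optimal exponent in the Alexandrov principle.

For scalar *elliptic* equations in the plane, the exponents $p_\pm$ come from Astala's theorem [As]; see [LN, AIS, PV]. Iwaniec's conjecture on the norm of the Beurling transform was recently proved in [A+], following [Gu]. That paper also announces consequences for elliptic equations in all dimensions, anticipated in [IS]. We claim no priority for the elliptic case.

### Results

Write $V=\mathbb R^{m\times d}\times\mathbb R^m$ and
$$\mathcal Du=(Du,\sqrt\lambda\,u),\qquad F=(F',F_0),\qquad \mathbf A=A\oplus I .$$
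For the conormal problem, let $W_p=W^{1,p}(\Omega)$ and take test functions in $C_c^\infty(\mathbb R^{1+d})$. For the Dirichlet problem, let $W_p=W^{1,p}_0(\Omega)$ and take test functions in $C_c^\infty(\mathbb R\times\Omega)$. A solution of (1.1) is a function $u\in L^p(\mathbb R;W_p)$ such that
$$\int -u\cdot\varphi_t+(\mathbf A\mathcal Du+F)\cdot\mathcal D\varphi=0$$
for all test functions $\varphi$. Theorems 1 and 3 hold for both boundary conditions.

**Theorem 1.** *Let $\Omega$ be any convex domain, for instance $\mathbb R^d$, and let $p_-<p<p_+$. For each $F\in L^p$, equation (1.1) has a unique solution, and*
$$\|\mathcal Du\|_p\le\frac{\|F\|_p}{K^{-1}-|1-2/p|}.$$

The constant is independent of $d$, $m$, $\lambda$ and $\Omega$.

The next theorem is the parabolic counterpart of the theorems of Astala and of Petermichl and Volberg. It applies to $J=A\,Du$ and to nonlinear fluxes $J=\mathbf a(t,x,u,Du)$.

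**Theorem 2.** *Let $O\subset\mathbb R^{1+d}$ be open and let $u,Du,J\in L^{p_-}_{\rm loc}(O)$. Suppose that $u_t=\operatorname{div}J$ in distributions and*
$$|Du|^2+|J|^2\le(K+K^{-1})\,J\cdot Du\quad\text{a.e.}$$
*Then $Du\in L^{p_+,\infty}_{\rm loc}(O)$.*

A domain is *$(\gamma,R_0)$-Reifenberg flat* if for all $z\in\partial\Omega$ and $0<r\le R_0$ there is a unit vector $\nu$ with
$$\{y\in B_r(z):(y-z)\cdot\nu>\gamma r\}\subset\Omega\cap B_r(z)\subset\{y:(y-z)\cdot\nu>-\gamma r\}.$$
Let $X_p$ be the space of $u\in L^p(\mathbb R;W_p)$ with $D_t^{1/2}u\in L^p$, normed by $\|D_t^{1/2}u\|_p+\|\mathcal Du\|_p$.

**Theorem 3.** *Let $p_-<p<p_+$. There are $\gamma,N>0$, depending only on $d,m,p,K$, with the following property. Let $\Omega$ be $(\gamma,R_0)$-Reifenberg flat, $\lambda\ge NR_0^{-2}$, and $F,h\in L^p$. Then (1.1), with $D_t^{1/2}h$ added on the right, has a unique solution $u\in X_p$, and*
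$$\|u\|_{X_p}\le N(\|F\|_p+\|h\|_p).$$

On $(p_-,p_+)$, this removes all regularity assumptions on the coefficients from the unweighted, unmixed-norm case of [DJK, Theorem 2.8].

For equations in nondivergence form, let $L\ge0$ be self-adjoint on $L^2(X)$, where $X$ is $\sigma$-finite, and suppose that $e^{-rL}$ is contractive on $L^1$. Examples are the Dirichlet and Neumann Laplacians of any open set. Let $L_p$ be the realization of $L$ in $L^p$. Fix $t_0<\infty$ and put
$$\mathcal W_p=\{u\in W^{1,p}(0,t_0;L^p)\cap L^p(0,t_0;D(L_p)):u(0)=0\}.$$

**Theorem 4.** *For $1<p<\infty$ and $u\in\mathcal W_p$,*
$$\|u_t-Lu\|_p\le(p^*-1)\|u_t+Lu\|_p. \tag{1.3}$$
*Let $a(t,x)$ be measurable with $K^{-1}\le a\le K$, and let $p_-<p<p_+$. For each $F\in L^p$, the equation $u_t+aLu=F$ has a unique solution in $\mathcal W_p$, and $\|Lu\|_p\le\|F\|_p/(K^{-1}-|1-2/p|)$.*

Inequality (1.3) is a sharp form of Lamberton's maximal regularity theorem [La] for symmetric semigroups.

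**Corollary 5.** *Let $d=1$ and $1<p<\infty$.*

1. *The estimate $\|u_t\|_p+\|u_{xx}\|_p\le N\|u_t-au_{xx}\|_p$ for the zero initial value problem on $(0,1)\times\mathbb R$, together with solvability, holds for all measurable $K^{-1}\le a\le K$ if and only if $p_-<p<p_+$.*
2. *Let $Q=(0,1)\times(-1,1)$, with parabolic boundary $\partial'Q$. The Alexandrov estimate*
$$\sup_Qu_+\le\sup_{\partial'Q}u_++N\|(u_t-au_{xx})_+\|_{L^p(Q)},\qquad u\in W^{1,2}_2(Q),$$
*holds for all such $a$ if and only if $p>\max\{3/2,\,p_-\}$.*

The positive statements above are the new ones. Their optimality follows from known counterexamples, chiefly those of [DL]; see Section 7.

### Method

The central fact, Theorem 3.1, is a sharp bound for a parabolic Beurling transform. For smooth compactly supported $u$ and $J$ it gives
$$u_t=\operatorname{div}J\quad\Longrightarrow\quad\|J+Du\|_p\le(p^*-1)\|J-Du\|_p .$$

We use the decomposition of Brézis and Strauss [BS]. Obstacle decompositions of this kind were applied to weak-type bounds in [OSS], and then in [Ou, BHV]. The paper [BHV] also treats nonlocal operators and notes the role of the decomposition in Iwaniec's problem. As in [BM, Gu, A+], we work with the integrand of Burkholder and Šverák.

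Here the decomposition is carried out in space-time, for a heat operator acting on vector potentials. Its boundary conditions are chosen so that convexity of $\Omega$ gives $L^1$-contractivity. The endpoints come from two monotonicity formulas. Reifenberg-flat domains are handled by an almost isometric reflection, in the spirit of Ahlfors' quasiconformal reflection, together with the half-derivative formulation of [DJK].

## 2. A subordination principle

In this section $L^p=L^p(Y;V)$, where $Y$ is $\sigma$-finite and $V$ is any Euclidean space. Call an operator $P$ *admissible* if $-P$ generates a strongly continuous semigroup $S_r$ on $L^2$ such that, for some $\lambda>0$,
$$\|S_rh\|_2\le e^{-\lambda r}\|h\|_2,\qquad \|S_rh\|_1\le\|h\|_1\qquad(h\in L^1\cap L^2).$$
Let $\pi_c$ be the nearest-point projection of $V$ onto the ball $\{|z|\le c\}$. Both $\pi_c$ and $I-\pi_c$ are $1$-Lipschitz.

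The following lemma is a version of the decomposition in [BS, Ou, BHV]. We include the proof.

**Lemma 2.1.** *Let $P$ be admissible, $f\in L^2$ and $s>0$. There is $\Phi\in D(P)$ such that $b=P\Phi$, $\mu=f-b$ and $G=\{\Phi\ne0\}$ satisfy*
$$|\mu|\le s,\qquad |\mu|=s\ \text{ on }G,\qquad s\int_{G^c}|b|\le\int_Gb\cdot\mu .$$

*Proof.* We first show that
$$\langle P\Phi,\pi_c(\Phi)\rangle\ge0\qquad(\Phi\in D(P),\ c>0). \tag{2.1}$$
Write $\Phi=\pi+\Psi$ with $\pi=\pi_c(\Phi)$. Then $\Psi\in L^1$ and $\pi\cdot\Psi=c|\Psi|$. Contractivity on $L^2$ gives $\langle\pi-S_r\pi,\pi\rangle\ge0$. Contractivity on $L^1$ gives $\langle\Psi-S_r\Psi,\pi\rangle\ge0$. Add these, divide by $r$, and let $r\to0$.

For $\varepsilon>0$ the map
$$\Phi\mapsto(I+\varepsilon P)^{-1}\big(\varepsilon f+\Phi-\pi_{\varepsilon s}(\Phi)\big)$$
is a strict contraction of $L^2$. Its fixed point satisfies $P\Phi_\varepsilon+\mu_\varepsilon=f$, where $\mu_\varepsilon=\varepsilon^{-1}\pi_{\varepsilon s}(\Phi_\varepsilon)$. Clearly $|\mu_\varepsilon|\le s$, and (2.1) gives $\|\mu_\varepsilon\|_2\le\|f\|_2$.

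The function $\Psi_\varepsilon=\Phi_\varepsilon-\varepsilon\mu_\varepsilon$ satisfies $\mu_\varepsilon\cdot\Psi_\varepsilon=s|\Psi_\varepsilon|$. Hence $(\mu_\varepsilon-\mu_\eta)\cdot(\Psi_\varepsilon-\Psi_\eta)\ge0$, and
$$\lambda\|\Phi_\varepsilon-\Phi_\eta\|_2^2\le-\langle\mu_\varepsilon-\mu_\eta,\Phi_\varepsilon-\Phi_\eta\rangle\le-\langle\mu_\varepsilon-\mu_\eta,\varepsilon\mu_\varepsilon-\eta\mu_\eta\rangle\le2(\varepsilon+\eta)\|f\|_2^2 .$$
So, along a sequence $\varepsilon\to0$, we have $\Phi_\varepsilon\to\Phi$ in $L^2$ and a.e., and $\mu_\varepsilon\to\mu$ weakly. Then $\Phi=P^{-1}(f-\mu)$ and $|\mu|\le s$. On $G$ we have $\mu_\varepsilon\to s\Phi/|\Phi|$ a.e., so $\mu=s\Phi/|\Phi|$ there. In particular $G$ has finite measure and $\Phi\in L^1$.

Let $E\subset G^c\cap\{b\neq0\}$ have finite measure, and put $\sigma=\mu1_G-s\frac b{|b|}1_E$. Then
$$\langle\Phi,\sigma\rangle=s\|\Phi\|_1\ge\langle S_r\Phi,\sigma\rangle,$$
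so $\langle b,\sigma\rangle\ge0$. Taking the supremum over $E$ gives the last assertion. ∎

For $x,y\ge0$ define the Burkholder–Šverák function
$$U_s(x,y)=\begin{cases}y^2-x^2,&x+y\le s,\\ s^2-2sx,&x+y>s.\end{cases}$$
It is continuous, and $|\partial_xU_s|+|\partial_yU_s|\le2s$. Directly from the definition,
$$-\min(x^2,2sx)\le U_s\le s^2-2sx,\qquad U_s\le y^2-x^2\ \text{ if }x\le s. \tag{2.2}$$
Also $|U_s|\le\min(z^2,2sz)$, where $z=x+y$.

**Proposition 2.2.** *Let $P$ be admissible, and let $T$ be a linear contraction of $L^2$ such that*
$$|TP\Phi|\le|P\Phi|\quad\text{a.e. on }\{\Phi=0\},\qquad\text{for all }\Phi\in D(P). \tag{2.3}$$
*Then $\int U_s(|f|,|Tf|)\le0$ for all $f\in L^2$ and $s>0$. Moreover $\|Tf\|_p\le(p^*-1)\|f\|_p$ for $1<p\le2$ and $f\in L^2\cap L^p$.*

*Proof.* Write $f=\mu+b$ as in Lemma 2.1. On $G$,
$$U_s(|f|,|Tf|)\le s^2-2f\cdot\mu=-|\mu|^2-2b\cdot\mu .$$
On $G^c$ we have $|Tb|\le|b|$. The Lipschitz bound and (2.2) then give
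$$U_s(|f|,|Tf|)\le U_s(|\mu|,|T\mu|)+2s|b|\le|T\mu|^2-|\mu|^2+2s|b| .$$
Therefore
$$\int U_s(|f|,|Tf|)\le\|T\mu\|_2^2-\|\mu\|_2^2+2s\int_{G^c}|b|-2\int_Gb\cdot\mu\le0 .$$

For $1<p<2$, direct integration gives the identity (cf. [BM])
$$\int_0^\infty s^{p-3}U_s(x,y)\,ds=\frac2{p(2-p)}\big(y-(p^*-1)x\big)(x+y)^{p-1}.$$
Take $x=|f|$ and $y=|Tf|$. By (2.2), the negative part of $s^{p-3}U_s$ is integrable on $(0,\infty)\times Y$ when $f\in L^p$. So we may exchange the integrals, and the right side has nonpositive integral over $Y$. The $L^p$ bound now follows from Burkholder's pointwise inequality [Bu]:
$$y^p-(p^*-1)^px^p\le p(1-1/p^*)^{p-1}\big(y-(p^*-1)x\big)(x+y)^{p-1}.\qquad∎$$

## 3. The parabolic Beurling transform

Let $\Omega$ be convex, and fix one of the two boundary conditions. For $f=(f',f_0)\in L^2(\mathbb R\times\Omega;V)$, let $u\in L^2(\mathbb R;W_2)$ be the unique energy solution of the heat equation
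$$\int-u\cdot\varphi_t+(\mathcal Du+f)\cdot\mathcal D\varphi=0\quad\text{for all test functions }\varphi. \tag{3.1}$$
Define
$$Tf=f+2\mathcal Du .$$

The energy identity $\langle\mathcal Du+f,\mathcal Du\rangle=0$ shows that $T$ is an isometry of $L^2$. The function $-u$ solves the backward heat equation with datum $Tf$. Thus $\iota T\iota T=I$, where $\iota$ is time reversal. So $T$ is unitary, and $T^*=T^{-1}=\iota T\iota$.

**Theorem 3.1.** *For $f\in L^2$ and $s>0$,*
$$\int U_s(|f|,|Tf|)\le0,\qquad\int U_s(|Tf|,|f|)\le0. \tag{3.2}$$
*For $1<p<\infty$ and $f\in L^2\cap L^p$, we have $\|Tf\|_p\le(p^*-1)\|f\|_p$.*

*Proof.* Since $T^*=T^{-1}=\iota T\iota$, it suffices to prove the first inequality in (3.2) and the bound for $p\le2$. In Steps 1–3 we assume that $\Omega$ is bounded and smooth, with outer normal $n$ and second fundamental form $\mathrm{II}\ge0$. When $d=1$, set $\mathrm{II}=0$.

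*Step 1: an admissible operator.* Define a closed space $\mathcal V$ of fields $\Phi=(\Phi',\Phi_0)\in H^1(\Omega;V)$, and a boundary form $\beta\ge0$, as follows.

- Conormal case: the rows $\Phi_i'$ are tangent to $\partial\Omega$, and $\beta(v,w)=\mathrm{II}(v,w)$.
- Dirichlet case: the rows $\Phi_i'$ are normal to $\partial\Omega$, $\Phi_0=0$ on $\partial\Omega$, and $\beta(v,w)=(\operatorname{tr}\mathrm{II})\,v\cdot w$.

Let $L\ge0$ be the self-adjoint operator of the closed form
$$\mathcal E(\Phi,\Psi)=\int_\Omega D\Phi\cdot D\Psi+\sum_{i=1}^m\int_{\partial\Omega}\beta(\Phi_i',\Psi_i'),\qquad\Phi,\Psi\in\mathcal V.$$
By interior regularity, $D(L)\subset H^2_{\rm loc}(\Omega)$ and $L\Phi=-\Delta\Phi$.

If $\Phi\in\mathcal V$, then $\pi_c(\Phi)$ is pointwise a nonnegative multiple of $\Phi$, so it lies in $\mathcal V$. Since $\pi_c$ is monotone and $\beta\ge0$, we have $\mathcal E(\Phi,\pi_c(\Phi))\ge0$. Test the equation $\Phi+rL\Phi=h$ with $\pi_c(\Phi)/c$ and let $c\to0$. This gives $\|\Phi\|_1\le\|h\|_1$. Hence $e^{-rL}=\lim_j(I+rL/j)^{-j}$ is contractive on $L^1$.

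It follows that $P=\partial_t+L+\lambda$ is admissible on $\mathbb R\times\Omega$, with semigroup
$$S_r\Phi(t)=e^{-r(L+\lambda)}\Phi(t-r).$$
The Fourier transform in $t$ and the spectral theorem give $D(P)=H^1(\mathbb R;L^2)\cap L^2(\mathbb R;D(L))$.

*Step 2: gradients of eigenfunctions.* Let $-\Delta\psi=\theta\psi$, with the Neumann or the Dirichlet condition respectively. Then $\psi$ is smooth on $\overline\Omega$, and $\nabla\psi$ is tangent, respectively normal, to $\partial\Omega$. For tangent, respectively normal, vectors $v$,
$$D^2\psi(v,n)=-\beta(v,\nabla\psi)\quad\text{on }\partial\Omega .$$
In the first case, this follows by differentiating $\nabla\psi\cdot n=0$ along $v$. In the second, it follows from $0=\Delta\psi=D^2\psi(n,n)+(\operatorname{tr}\mathrm{II})\,\partial_n\psi$ on $\partial\Omega$.

Integrating by parts, we find that every $\mathbb R^m$-valued eigenfunction $\psi$ satisfies
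$$\mathcal D\psi\in\mathcal V,\qquad\mathcal E(\Phi,\mathcal D\psi)=\theta\int_\Omega\Phi\cdot\mathcal D\psi\quad(\Phi\in\mathcal V). \tag{3.3}$$

*Step 3: $TP$ is a differential operator.* Let $\Phi\in D(P)$, $f=P\Phi$ and $w=\operatorname{div}\Phi'-\sqrt\lambda\,\Phi_0$. For an eigenfunction $\psi$, the boundary conditions give
$$c(t):=\int_\Omega w\cdot\psi=-\int_\Omega\Phi\cdot\mathcal D\psi .$$
By (3.3),
$$c'+(\theta+\lambda)c=-\int_\Omega f\cdot\mathcal D\psi .$$
If $u$ solves (3.1), then $\int_\Omega u\cdot\psi$ satisfies the same equation. That equation has only one solution in $L^2(\mathbb R)$, and the eigenfunctions are complete. So $u=w$, and
$$TP\Phi=\Phi_t-\Delta\Phi+\lambda\Phi+2\mathcal D\big(\operatorname{div}\Phi'-\sqrt\lambda\,\Phi_0\big).$$
The derivatives of a Sobolev function vanish a.e. on its zero set. Applying this on slices, we see that $\Phi_t$, $D\Phi$ and $D^2\Phi$ vanish a.e. on $\{\Phi=0\}$. Thus (2.3) holds, and Proposition 2.2 applies.

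*Step 4: general convex $\Omega$.* Exhaust $\Omega$ by increasing bounded smooth convex domains $\Omega_j$. Let $u_j$ solve (3.1) in $\Omega_j$, and put $Z_j=1_{\Omega_j}\mathcal Du_j$. Then $\|Z_j\|_2^2=-\langle f,Z_j\rangle$, so $Z_j$ is bounded in $L^2$.

Every weak limit of $Z_j$ has the form $\mathcal Du$, where $u\in L^2(\mathbb R;W_2)$ solves (3.1) in $\Omega$. By uniqueness, $Z_j\to\mathcal Du$ weakly. Moreover $\|Z_j\|_2^2\to-\langle f,\mathcal Du\rangle=\|\mathcal Du\|_2^2$, so the convergence is strong. The inequality for $U_s$ passes to the limit because $U_s$ is continuous and $|U_s|\le(x+y)^2$. The $L^p$ bound passes to the limit by Fatou's lemma. ∎

**Proof of Theorem 1.** We use the classical Neumann series argument of Bojarski and Meyers. Put $M=(\mathbf A-I)(\mathbf A+I)^{-1}$. Condition (1.2) says that the operator norm of $M$ is at most $k$. In particular, the transpose $A^{\mathsf T}$ is also $K$-elliptic.

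Let $F\in L^2\cap L^p$. Since $k(p^*-1)<1$, the equation
$$f=MTf+(I-M)F \tag{3.4}$$
is solved by a Neumann series converging in both $L^2$ and $L^p$. Let $u$ solve (3.1) with this $f$. Since $I-M=2(\mathbf A+I)^{-1}$, equation (3.4) is equivalent to $\mathcal Du+f=\mathbf A\mathcal Du+F$. So $u$ solves (1.1). From $2\mathcal Du=Tf-f$ we get
$$\|\mathcal Du\|_p\le\frac{p^*}2\|f\|_p\le\frac{p^*(1+k)}{2(1-k(p^*-1))}\|F\|_p=\frac{\|F\|_p}{K^{-1}-|1-2/p|}. \tag{3.5}$$
As $\partial\Omega$ is locally Lipschitz, $W_2\cap W^{1,p}\subset W_p$. Hence $u\in L^p(\mathbb R;W_p)$. Existence for all $F\in L^p$ follows by density.

For uniqueness, let $u$ be a solution with $F=0$, and let $G\in L^{p'}$. By what we have proved and time reversal, there is $v\in L^{p'}(\mathbb R;W_{p'})$ with
$$\int v\cdot\varphi_t+(\mathbf A^{\mathsf T}\mathcal Dv+G)\cdot\mathcal D\varphi=0$$
for all test functions $\varphi$. By density, we may test each equation with a time mollification of the other solution, using an even kernel. The time-derivative terms then coincide. Subtracting and passing to the limit gives $\int G\cdot\mathcal Du=0$. Thus $u=0$. ∎

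## 4. The endpoints

In this section $\Omega=\mathbb R^d$ and $\lambda=1$. Let $\Gamma$ be the fundamental solution of $\partial_t-\Delta+1$. The operator $T$ extends consistently to all $L^p$ with $1<p<\infty$, and
$$Tf=f+2\mathcal D\,\Gamma*(\operatorname{div}f'-f_0)$$
in distributions.

**Lemma 4.1.** *Let $M$ be a measurable field of linear maps of $V$ with norm at most $k$. Suppose that $f\in L^{p_-}$ and $f=MTf+h$, where $h\in L^1\cap L^q$ and $p_-<q<\infty$. If $q<p_+$, then $f,Tf\in L^q$. If $q>p_+$, then $f,Tf\in L^{p_+,\infty}$.*

*Proof. Step 1: if $g\in L^{p_-}+L^2$ and $g=MTg$, then $g=0$.* Put $x=|g|$, $y=|Tg|$ and $z=x+y$. Then $\min(z^2,z^{p_-})$ is integrable. Since $|U_s|\le C_s\min(z^2,z^{p_-})$, the first inequality in (3.2) extends to $g$ by approximation.

From $x\le ky$ we get $y-x\ge z/K$ and $2x\le(1-1/K)z$. Checking the cases $z\le s$ and $z>s$ gives
$$K\,U_s(x,y)\ge z^2-(z-s)_+^2-(K+1)\,s\,(z-s)_+ .$$
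Hence $\psi(s)=\int\big(z^2-(z-s)_+^2\big)$ satisfies $\psi\le\frac{K+1}2s\psi'$. As $2-p_-=\frac2{K+1}$, this means that
$$s\mapsto s^{p_--2}\psi(s)\quad\text{is nondecreasing.}$$
For $s\ge1$, the integrand of $s^{p_--2}\psi(s)$ is at most $2\min(z^2,z^{p_-})$. It tends to zero pointwise as $s\to\infty$. So this nonnegative nondecreasing function tends to zero. Therefore $\psi\equiv0$ and $g=0$.

*Step 2.* The series $\sum_j(MT)^jh$ converges in $L^r$ for every $r\in(p_-,p_+)$ with $r\le q$. Taking $r\le2$ shows that its sum lies in $L^{p_-}+L^2$. By Step 1 the sum equals $f$. So $f,Tf\in L^r$ for all these $r$, which proves the first assertion.

*Step 3.* Let $q>p_+$. Decreasing $q$, we may assume that $r=(p_+-1)q'$ lies in $(2,p_+)$. Now put $x=|f|$, $y=|Tf|$ and $z=x+y$. By Step 2, $z\in L^2\cap L^r$.

Add $\int(y^2-x^2)=0$ to the second inequality in (3.2). This gives
$$\int(z-s)_+\,(y-x-s)\le0 .$$
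From $x\le ky+|h|$ we get $K(y-x)\ge z-(K+1)|h|$. Hence $\phi(s)=\int(z-s)_+^2$ satisfies
$$\phi+\frac{K-1}2s\phi'\le(K+1)\int(z-s)_+|h| .$$
Since $p_+-2=\frac2{K-1}$, this says that
$$(s^{p_+-2}\phi)'\le Cs^{p_+-3}\int(z-s)_+|h| .$$
Integrate from $0$, using $\phi\le\|z\|_2^2$. We obtain
$$s^{p_+}|\{z>2s\}|\le s^{p_+-2}\phi(s)\le C\int z^{p_+-1}|h|\le C\|z\|_r^{p_+-1}\|h\|_q<\infty.\qquad∎$$

**Proof of Theorem 2.** The hypothesis says that $|J-Du|\le k|J+Du|$. So there is a measurable field $M$, of rank at most one and norm at most $k$, with
$$(J-Du,0)=M(J+Du,0).$$
Extend $M$ by zero outside $O$.

Suppose that $u,Du\in L^p_{\rm loc}$ for some $p\ge p_-$. Then $J\in L^p_{\rm loc}$, since $|J|\le K|Du|$. Let $p<q<\infty$ satisfy $\frac1p-\frac1q<\frac1{d+2}$. Both $\Gamma$ and $D\Gamma$ lie in $L^r$ for $1\le r<\frac{d+2}{d+1}$. So convolution with either maps $L^1\cap L^p$ into $L^1\cap L^q$.

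For $\zeta\in C_c^\infty(O)$, put $v=\zeta u$ and $e=(\zeta_t+\zeta)u-J\,D\zeta$. Then
$$v_t-\Delta v+v=\operatorname{div}(\zeta J-Dv)+e .$$
Convolving with $\Gamma$ gives $v\in L^q$. As $\zeta$ is arbitrary, $u\in L^q_{\rm loc}$.

For $f=(\zeta J-Dv,0)$, the same equation gives $Tf=f+2\mathcal D(v-\Gamma*e)$. Consequently
$$f=\zeta\,(J-Du,0)+e_1,\qquad Tf=\zeta\,(J+Du,0)+e_2,\qquad e_1,e_2\in L^1\cap L^q .$$
Thus $f\in L^{p_-}$ and $f=MTf+(e_1-Me_2)$. By Lemma 4.1, $Du\in L^q_{\rm loc}$ if $q<p_+$, and $Du\in L^{p_+,\infty}_{\rm loc}$ if $q>p_+$. Starting from $p=p_-$, we reach the second case in finitely many steps. ∎

## 5. Reifenberg-flat domains

Let $\Omega$ be $(\gamma,R_0)$-Reifenberg flat, with $\gamma$ small. No point of $\partial\Omega$ is a density point of $\partial\Omega$, so $|\partial\Omega|=0$. By [LMS, Jo], $\Omega$ is a $W^{1,p}$ extension domain. In particular, restrictions of functions in $C_c^\infty(\mathbb R^d)$ are dense in $W^{1,p}(\Omega)$. Put
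$$\delta=\operatorname{dist}(\cdot,\partial\Omega),\qquad r_0=R_0/1000,\qquad\Sigma=\{x\notin\overline\Omega:\delta(x)<r_0\}.$$

**Lemma 5.1.** *If $\gamma\le\gamma_1(d)$, there is a smooth injective map $R:\Sigma\to\Omega$ whose image contains $\Omega\cap\{\delta<r_0/2\}$, and such that*
$$|R(x)-x|\le3\delta(x),\qquad|\delta(R(x))-\delta(x)|\le C\gamma\,\delta(x),\qquad\operatorname{dist}(DR(x),O(d))\le C\gamma .$$
*Here $C=C(d)$, and $O(d)$ is the orthogonal group.*

*Proof.* Let $\varrho$ be the signed distance to $\partial\Omega$, positive in $\Omega$. For $x$ with $0<\delta(x)<10r_0$, choose a nearest boundary point $\hat x$. Let $\nu_x$ be the vector given by flatness at $\hat x$ with radius $100\delta(x)$. Put
$$\ell_x(z)=(z-\hat x)\cdot\nu_x,\qquad\sigma_x(z)=z-2\ell_x(z)\nu_x .$$
Flatness gives $|\varrho-\ell_x|\le100\gamma\delta(x)$ on $B_{30\delta(x)}(\hat x)$. In particular,
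$$|\sigma_x(x)-x|\le2\delta(x),\qquad|\varrho(\sigma_x(x))+\varrho(x)|\le C\gamma\delta(x). \tag{5.1}$$

Suppose that two such points satisfy $|x-y|\le5\delta(x)$ and $\frac12\le\delta(y)/\delta(x)\le2$. Then the affine functions $\ell_x$ and $\ell_y$ are both within $C\gamma\delta(x)$ of $\varrho$ on $B_{\delta(x)}(x)$. Hence
$$|\sigma_x-\sigma_y|+\delta(x)\,|D\sigma_x-D\sigma_y|\le C\gamma\delta(x)\quad\text{on }B_{10\delta(x)}(x). \tag{5.2}$$

Write $B^x=B_{\delta(x)/4}(x)$. Take a Whitney partition of unity $\phi_j\in C_c^\infty(B^{x_j})$ on $\mathbb R^d\setminus\overline\Omega$, with bounded overlap and $|D\phi_j|\le C/\delta(x_j)$. Define
$$R=\sum_j\phi_j\sigma_{x_j}$$
at exterior points with $\delta<2r_0$. By (5.2), for each $x\in\Sigma$,
$$|R-\sigma_x|+\delta(x)\,|DR-D\sigma_x|\le C\gamma\delta(x)\quad\text{on }B^x. \tag{5.3}$$
Together with (5.1), this gives the three estimates and $R(\Sigma)\subset\Omega$. For small $\gamma$, (5.3) and the contraction principle also show that $R$ is injective on $B^x$ and that $R(B^x)\supset B_{\delta(x)/8}(\sigma_x(x))$.

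If $x\in\Sigma$ and $R(x)=y$, then (5.2) and (5.3) give $|x-\sigma_y(y)|\le C\gamma\delta(y)$. So any other preimage of $y$ lies in $B^x$, and therefore equals $x$.

Finally, let $y\in\Omega$ with $\delta(y)<r_0/2$, and put $x=\sigma_y(y)$. By (5.1), $B^x\subset\Sigma$. By (5.2), $|\sigma_x(x)-y|\le C\gamma\delta(x)$. Hence $y\in R(B^x)$. ∎

**Proof of Theorem 3.** Let $D_t^{1/2}$ and $H$ be the Fourier multipliers $|\tau|^{1/2}$ and $i\operatorname{sgn}\tau$ in time, so that $\partial_t=D_t^{1/2}HD_t^{1/2}$. For a bounded function $\rho=\rho(x)$, put
$$\mathcal B_{A,\rho}(u,\varphi)=\int\rho\,\big(HD_t^{1/2}u\cdot D_t^{1/2}\varphi+\lambda u\cdot\varphi\big)+A\,Du\cdot D\varphi,\qquad\mathcal B_A=\mathcal B_{A,1}.$$
As in [DJK], the equation means that
$$\mathcal B_A(u,\varphi)=\int h\cdot D_t^{1/2}\varphi-F\cdot\mathcal D\varphi\qquad(\varphi\in X_{p'}).$$
It suffices to prove
$$\|u\|_{X_p}\le N\|\mathcal B_A(u,\cdot)\|_{X_{p'}^*}\qquad(u\in X_p). \tag{5.4}$$
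Indeed, after time reversal the same bound applies to the adjoint, with $p'$ and $A^{\mathsf T}$. The spaces are reflexive, so $u\mapsto\mathcal B_A(u,\cdot)$ is then an isomorphism. We assume throughout that $\lambda R_0^2\ge1$.

*Step 1: the whole space.* Fix $K'>K$ with $|1-2/p|<1/K'$, and let $A$ be $K'$-elliptic on $\mathbb R^{1+d}$. The heat operator $v\mapsto\mathcal B_I(v,\cdot)$ is an isomorphism $X_p\to X_{p'}^*$, with bounds independent of $\lambda$. This follows from the Marcinkiewicz multiplier theorem; see also [DJK, Proposition 3.3].

Given $u$, put $\ell=\mathcal B_A(u,\cdot)$ and solve $\mathcal B_I(v,\cdot)=\ell$. Then $u-v$ solves (1.1) with $F=(\mathbf A-I)\mathcal Dv$. Theorem 1 gives $\|\mathcal Du\|_p\le N\|\ell\|$. Hence $\|\mathcal B_I(u,\cdot)\|\le N\|\ell\|$, and (5.4) follows.

Since $H$ is bounded on $L^p$, (5.4) remains true for $\mathcal B_{A,\rho}$ whenever $\|\rho-1\|_\infty$ is small in terms of $d,m,p,K'$.

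*Step 2: $u$ supported in $\{\delta\le r_0/8\}$.* Take the upper sign for the conormal problem and the lower sign for the Dirichlet problem. On $\Sigma$ define
$$\tilde u=\pm u\circ R,\qquad\rho=|\det DR|,\qquad\tilde A\xi\cdot\eta=\rho\,A(t,R(x))\big(\xi\,DR^{-1}\big)\cdot\big(\eta\,DR^{-1}\big),$$
where $DR^{-1}$ is the inverse matrix. Put $(\tilde u,\rho,\tilde A)=(u,1,A)$ on $\Omega$, and $(\tilde u,\rho,\tilde A)=(0,1,I)$ elsewhere.

Condition (1.2) is invariant under orthogonal changes of the variable $x$. So for small $\gamma$, $\tilde A$ is $K'$-elliptic and $\rho$ is as close to $1$ as Step 1 requires. Let $\chi$ be a function of $\delta$ with $|D\chi|\le C/R_0$, equal to $1$ for $\delta\le r_0/6$ and to $0$ for $\delta\ge r_0/3$.

We check that $\tilde u\in X_p(\mathbb R^d)$. The map equal to the identity on $\overline\Omega$ and to $R$ on $\Sigma$ is continuous and has bounded derivative on $\Sigma$, so it is locally Lipschitz. Approximate $u(t)$ in $W^{1,p}(\Omega)$ by functions $\chi u_j$, with $u_j\in C_c^\infty(\mathbb R^d)$, respectively $u_j\in C_c^\infty(\Omega)$. Their extensions are Lipschitz. By a change of variables and $|\partial\Omega|=0$, these extensions converge to $\tilde u(t)$ in $W^{1,p}(\mathbb R^d)$. The extension also commutes with $D_t^{1/2}$.

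For $\varphi\in X_{p'}(\mathbb R^d)$, put
$$\varphi^\sharp=\chi\,(\varphi\pm\varphi\circ R^{-1})\quad\text{on }\Omega.$$
Then $\|\varphi^\sharp\|_{X_{p'}}\le C\|\varphi\|_{X_{p'}}$. In the Dirichlet case $\varphi^\sharp(t)\in W_0^{1,p'}(\Omega)$. This holds for smooth compactly supported $\varphi$ because $|\varphi^\sharp|\le C_\varphi\delta$, and in general by density. A change of variables gives
$$\mathcal B_{\tilde A,\rho}(\tilde u,\varphi)=\mathcal B_A(u,\varphi^\sharp).$$
So Step 1 implies (5.4) for $u$.

*Step 3: general $u$.* If $u$ is supported in $\{\delta\ge r_0/16\}$, then (5.4) follows from Step 1 by extending $u$ by zero and cutting off the test functions.

In general, write $u=\eta_1u+\eta_2u$. Here $0\le\eta_i\le1$ are functions of $\delta$, supported in $\{\delta\le r_0/8\}$ and $\{\delta\ge r_0/16\}$ respectively, with $|D\eta_i|\le C/R_0$. We have
$$|\mathcal B_A(\eta_iu,\varphi)-\mathcal B_A(u,\eta_i\varphi)|\le\frac{CK}{R_0\sqrt\lambda}\|u\|_{X_p}\|\varphi\|_{X_{p'}} .$$
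Apply (5.4) to each $\eta_iu$. The error is absorbed once $\lambda R_0^2$ is large. ∎

## 6. Equations in nondivergence form

**Proof of Theorem 4.** For $\lambda>0$, the operator $P=\partial_t+L+\lambda$ is admissible on $\mathbb R\times X$, as in Section 3. Put
$$T_\lambda=I-2LP^{-1}=(\partial_t+\lambda-L)P^{-1}.$$
Its symbol is $(i\tau+\lambda-\theta)/(i\tau+\lambda+\theta)$ with $\theta\ge0$. So $T_\lambda$ is a contraction of $L^2$, and $T_\lambda^*=\iota T_\lambda\iota$.

If $\Phi\in D(P)$, then $\Phi_t=0$ a.e. on $\{\Phi=0\}$. On this set $T_\lambda P\Phi=-L\Phi=-P\Phi$. Thus (2.3) holds, even when $L$ is nonlocal. Proposition 2.2 and duality give $\|T_\lambda\|_{p\to p}\le p^*-1$ for $1<p<\infty$.

Let $f\in L^2\cap L^p$ on $(0,t_0)\times X$, and extend it by zero. As $\lambda\to0$, $P^{-1}f$ converges in $L^2\cap L^p$ on $(0,t_0)\times X$ to
$$u(t)=\int_0^te^{-(t-r)L}f(r)\,dr.$$
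Since $L$ is closed, weak compactness gives $\|f-2Lu\|_p\le(p^*-1)\|f\|_p$. By density, $\partial_t+L$ maps $\mathcal W_p$ onto $L^p$. It is injective by Duhamel's formula. This proves (1.3).

Write $f=u_t+Lu$ and $Tf=u_t-Lu$. The equation $u_t+aLu=F$ is exactly (3.4) with $M=(a-1)/(a+1)$. So it is uniquely solvable. Since $2Lu=f-Tf$, the computation (3.5) gives the estimate. ∎

**Proof of Corollary 5.** In (1), sufficiency is Theorem 4. If $p\notin(p_-,p_+)$, then $p$ is one of the two critical exponents for some $K'\in(1,K]$. The estimate then fails by [DL, Theorems 2.2 and 2.4].

For sufficiency in (2), we may assume $\max\{3/2,p_-\}<p<2$. Apply Theorem 4 with the Dirichlet Laplacian on $(-1,1)$. It gives $v\in W^{1,2}_2(Q)$ with
$$v_t-av_{xx}=(u_t-au_{xx})_+,\qquad v=0\text{ on }\partial'Q .$$
By Theorem 4 and the embedding $W^{1,2}_p\subset C$ for $p>3/2$, we have $\sup|v|\le N\|(u_t-au_{xx})_+\|_p$. Krylov's maximum principle for $W^{1,2}_2$ subsolutions [K1] gives $u-v\le\sup_{\partial'Q}u_+$.

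For $p\le3/2$ the estimate fails with $a=1$, because the heat kernel is not in $L^3$ near its pole. For $p\le p_-$ it fails by [DL, Theorem 2.6(ii)]. ∎

## 7. Optimality

**Proposition 7.1.** *Let $p\in(1,\infty)\setminus(p_-,p_+)$. For every $d$, $m$, $\Omega$ and $\lambda$, there is a coefficient $A=a(t,x_1)I$ with $K^{-1}\le a\le K$ for which the conclusions of Theorems 1 and 3 fail, whatever the constant in the estimate.*

*Proof.* Decreasing $K$, we may assume $p=p_\pm$. By [DL, Theorem 2.2(ii)], there are a measurable $a$ with values in $[K^{-1},K]$ and smooth functions $\phi_j(t,x_1)$, compactly supported in a fixed rectangle, such that
$$\|\partial_1\phi_j\|_\infty+\|\partial_t\phi_j-a\,\partial_1^2\phi_j\|_{p_+}\le C,\qquad\|\partial_1^2\phi_j\|_{p_+}\to\infty .$$
Put $u_j=\partial_1\phi_j(t,x_1)\,\chi(x_2,\dots,x_d)$, with a fixed nonzero $\mathbb R^m$-valued bump function $\chi$ (a constant if $d=1$). After a parabolic rescaling and a translation, the supports lie in $\mathbb R\times\Omega$. Then $u_j$ solves (1.1) with data $F_j$ bounded in $L^{p_+}$, while $\|Du_j\|_{p_+}\to\infty$. This settles $p=p_+$.

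Suppose that the problem with coefficient $a(-t,x_1)$ were solvable in $L^{p_-}$, with a bound. Testing its time-reversed solutions against $u_j$ would give $\|\mathcal Du_j\|_{p_+}\le N\|F_j\|_{p_+}$, a contradiction. ∎

It follows that $\|T\|_{p\to p}=p^*-1$ on every convex domain. Indeed, a smaller norm would make the proof of Theorem 1 work at a critical exponent. For the same reason, the constant in (1.3) is optimal for $L=-\partial_x^2$.

In Theorem 2, $L^{p_+,\infty}$ cannot be replaced by $L^{p_+}$ in any dimension, by [DL, Corollary 2.3]. For $d\ge2$, the exponent $p_-$ in the hypothesis cannot be lowered. This is shown by Serrin's stationary solution $r^{-1/K}\cos\vartheta$ in two of the variables, with radial conductivity $K$ and angular conductivity $K^{-1}$ [Se].
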